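\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,slashed,enumerate,hyperref}
\usepackage[letterpaper,margin=1.1in]{geometry}

\newcommand{\p}{\partial}
\newcommand{\bp}{\overline\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Di}{\slashed{D}}
\newcommand{\oX}{\overline{X}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
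\numberwithin{equation}{section}

\begin{document}

\title{Scalar curvature rigidity of asymptotically Calabi manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete spin manifold of nonnegative scalar curvature is Calabi-Yau if its metric converges uniformly to a Calabi model at infinity and its spin structure agrees there with that of the model. It is then the complement of a smooth anticanonical divisor in a weak Fano manifold, and the metric is the generalized Tian-Yau metric in its K\"ahler class. No complex structure, rate of decay, or bound on derivatives of the metric is assumed.
\end{abstract}

\maketitle

\section{Introduction}

The complete Ricci-flat K\"ahler metrics of Tian and Yau \cite{TY} on complements of smooth anticanonical divisors share one kind of geometry at infinity. We ask how little of this geometry is needed in order to recognize them. We first recall the model.

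\subsection{Asymptotically Calabi metrics}
Let $n\geq 2$, let $D$ be a compact K\"ahler manifold of dimension $n-1$ with trivial canonical bundle, and let $L\to D$ be ample, with $\deg L=\int_Dc_1(L)^{n-1}$. Let $\omega_D\in 2\pi c_1(L)$ be Ricci-flat, and let $h$ be a hermitian metric on $L$ with curvature form $\omega_D$. On the \emph{Calabi model space} $\Ca=\{\xi\in L:0<|\xi|_h<1\}$ put
\[
t=-\log|\xi|_h^2,\qquad z=t^{1/n},\qquad s=\sqrt{2/n}\,z^{n/2},\qquad \epsilon=\frac{2}{ns},\qquad \theta=\tfrac12d^ct .
\]
Here $d^cf=-df\circ I$, so $\theta$ is a connection form with $d\theta=\omega_D$. The Calabi ansatz is
\begin{equation}\label{e:model}
\omega_\Ca=\frac{n}{n+1}\sqrt{-1}\p\bp z^{n+1}=d(z\theta),\qquad g_\Ca=z\,(g_D+ds^2+\epsilon^2\theta^2).
\end{equation}
It has a parallel holomorphic volume form $\Omega_\Ca$, and hence a preferred spin structure.

Hein, Sun, Viaclovsky and Zhang \cite{HSVZ} call a Calabi-Yau manifold $(X,I,\omega,\Omega)$ asymptotically Calabi if $I$, $\omega$ and $\Omega$ converge to their models at a rate $e^{-\delta z^{n/2}}$, with all derivatives. Their main result \cite[Theorem 1.2]{HSVZ} is that such an $X$ compactifies to a weak Fano manifold, and that $\omega$ is given by the Tian-Yau construction and is unique among metrics with this decay. Their hypothesis forces $[\omega]$ to be compactly supported. For $n\geq3$, Y.~Chen \cite{Chen} extended the construction to all K\"ahler classes, with decay $O(z^{-1})$. She proved uniqueness among metrics whose difference decays polynomially, and raised the problems of compactification and of uniqueness under weaker decay.

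The \emph{generalized Tian-Yau metrics} are the following. Let $\oX$ be a weak Fano manifold, that is, a projective manifold with $-K_{\oX}$ nef and big. Let $D'$ be a smooth anticanonical divisor with ample normal bundle and defining section $S_{D'}$, and put $\Omega=S_{D'}^{-1}$. For a hermitian metric of positive curvature near $D'$, let
\begin{equation}\label{e:ansatz}
\omega_m=\sqrt{-1}\p\bp\,(-\log|S_{D'}|^2)^{\frac{n+1}{n}}.
\end{equation}
Given $c>0$ and a K\"ahler class on $\oX\setminus D'$, compactly supported if $n=2$, there is a K\"ahler form in this class with volume form $c(\sqrt{-1})^{n^2}\Omega\wedge\overline\Omega$ which is uniformly equivalent to $\omega_m$ near $D'$; see \cite[Theorem 2.9]{HSVZ} and \cite[Theorem 1.3]{Chen}.

We replace the hypotheses of \cite{HSVZ} by Riemannian ones.

\begin{definition}\label{d:AC}
A complete connected Riemannian manifold $(X^{2n},g)$ is \emph{$C^0$-asymptotically Calabi} if there are a Calabi model space and a diffeomorphism $\Phi$ from $\{z>z_0\}\subset\Ca$ onto an open subset of $X$ such that $X\setminus\Phi(\{z>z_1\})$ is compact for all $z_1\geq z_0$ and
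\[
|\Phi^*g-g_\Ca|_{g_\Ca}\to0\qquad\text{as }z\to\infty .
\]
A spin structure on $X$ is \emph{compatible} if $\Phi$ pulls it back to the preferred spin structure of $\Ca$.
\end{definition}

Our main result is as follows.

\begin{theorem}\label{t:main}
Let $(X^{2n},g)$ be $C^0$-asymptotically Calabi, with a compatible spin structure and with scalar curvature $R_g\geq0$. Then there is a complex structure $I$ on $X$ for which the following hold.
\begin{enumerate}[(i)]
\item The metric $g$ is Ricci-flat and K\"ahler, with a parallel holomorphic volume form $\Omega$.
\item $(X,I)=\oX\setminus D'$, where $\oX$ is a weak Fano manifold and $D'$ is a smooth anticanonical divisor with ample normal bundle, along which $\Omega$ has a simple pole.
\item The K\"ahler form $\omega$ is a generalized Tian-Yau metric. It is the only K\"ahler form $\omega'\in[\omega]$ with $\omega'^n=\omega^n$ and $\omega'\leq Cz^{1/2}\omega$ at infinity.
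\end{enumerate}
\end{theorem}

The Calabi-Yau manifolds considered in \cite{HSVZ} and \cite{Chen} satisfy these hypotheses, and for $n\geq 3$ the structure $I$ produced by the proof is the given one. So Theorem \ref{t:main} also answers the compactification problem for Chen's class of metrics. The spin hypothesis cannot be dropped; see Proposition \ref{p:example}. We do not know whether it can be dropped when $g$ is Ricci-flat and $n\geq3$.

Part (i) belongs with Witten's proof of the positive mass theorem \cite{Witten}, its extension to Calabi-Yau fibered ends by Dai \cite{Dai}, and the local rigidity theorem of Dai, Wang and Wei \cite{DWW} for closed manifolds. Rigidity under $C^0$ decay in the asymptotically flat case has been studied recently; see \cite{MY}. Witten's argument does not apply directly here. It needs an approximately parallel spinor of finite energy, and the Dirac operator of $g$ involves derivatives of $g$ over which we have no control. Instead we square spinors into differential forms, since the exterior derivative does not depend on the metric. This gives an ordinary differential equation for the limiting length of a spinor along a long neck. The equation yields a spectral gap, which we carry along the Ricci-DeTurck flow to find small Dirac eigenvalues. It also shows that the corresponding eigenspinors converge to nonzero parallel spinors. This is done in Section \ref{s:spin}.

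Parts (ii) and (iii) are proved in Section \ref{s:comp} for $n\geq3$. There we use the gradient flow of a harmonic function to find a new model for the complex structure, to which $I$ converges exponentially.

\begin{corollary}\label{c:main}
There is a constant $C(n)$ with the following property. If $\deg L>C(n)$, or if $n\geq3$ and $b_1(D)>0$, then every $C^0$-asymptotically Calabi manifold modeled on $(D,L)$ and having a compatible spin structure has negative scalar curvature somewhere.
\end{corollary}

\subsection{The surface case}
When $n=2$ the model is an $\mathrm{ALH}^*$ end, and our result takes the following form.

\begin{theorem}\label{t:surface}
If $n=2$, then a manifold as in Theorem \ref{t:main} is an $\mathrm{ALH}^*$ gravitational instanton in the sense of \cite[Section 3]{HSVZ}.
\end{theorem}

This is proved in Section \ref{s:ALH} using the classification of Sun and Zhang \cite{SZ}. For Ricci-flat four-manifolds with such ends, see also the recent preprint \cite{GI}.

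\section{Parallel spinors}\label{s:spin}

This section proves part (i) of Theorem \ref{t:main}. We identify the ends of $X$ and $\Ca$ by $\Phi$. Let $Y_s$ be a level set of $s$, identified with the unit circle bundle $Y$ of $L$, and let $X_s$ be the compact region it bounds. We write $\fint_Y$ for the average over $Y_s$ with respect to $\theta\wedge\omega_D^{n-1}$, and $\|f\|_s^2=\fint_Y|f|^2$. The volume form of $g_\Ca$ is a constant times the product of this measure with $s\,ds$, or with $z^{n-1}dz$. It follows that for $s<s'$,
\begin{equation}\label{e:holder}
\big(\|f\|_s-\|f\|_{s'}\big)^2\leq C\,(z(s')-z(s))\int_{X_{s'}\setminus X_s}|df|^2 .
\end{equation}
A tensor or spinor is \emph{tempered} if its $L^2$ norm on $X_s$ grows at most polynomially in $s$.

The \emph{neck} $N(S,\ell)=\{|s-S|\leq\ell\}$ has length comparable to $\lambda=\ell z(S)^{1/2}$ when $1\leq \ell\leq S/2$. We use three facts about necks.
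\begin{enumerate}[(a)]
\item For $z^{-1}g_\Ca$, the Poincar\'e inequality holds on $Y_S$ and on $N(S,1)$ with a uniform constant.
\item $N(S,\ell)$ is comparable to a ball of radius $\lambda$ in the Ricci-flat metric $g_\Ca$. So, for any metric uniformly equivalent to $g_\Ca$, a function $f\geq0$ with $\Delta f\geq-C\lambda^{-2}f$ satisfies $\sup_{N(S,\ell/2)}f^2\leq C'\fint_{N(S,\ell)}f^2$; see \cite{SC}.
\item Unwrap the circle fibers over small balls of $D$. On these \emph{local covers}, $z(S)^{-1}g_\Ca$ converges smoothly to the product $D\times\RR^2$ as $S\to\infty$. We use coordinates $(s,y)$ on $\RR^2=\CC$, with $y$ along the fiber. Limits of lifted tensors are independent of $y$.
\end{enumerate}
The orthogonal splitting in \eqref{e:model} identifies $T\Ca$ isometrically with the pullback of $TD\oplus\RR^2$, and likewise for forms and spinors. We write $e=z^{-1/2}\p_s$ for the unit normal of $Y_s$ and for its dual $1$-form.

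\subsection{Spinors as differential forms}
We use the conventions of \cite{LM}. Let $\Sp=\Sp^+\oplus\Sp^-$ be the complex spinor bundle of a metric and $\Di$ its Dirac operator, so that $\Di^2=\nabla^*\nabla+R/4$. Let $\psi\mapsto\psi^c$ be charge conjugation. It is a parallel antilinear isometry that commutes with Clifford multiplication up to sign. Identify $\mathrm{End}(\Sp)$ with $\Lambda^*\otimes\CC$ by Clifford multiplication, scaled so that $\psi\otimes\varphi^*=\langle\cdot,\varphi\rangle\psi$ has norm $|\psi||\varphi|$. Then $d+d^*=\sum e_i\cdot\nabla_i$. Left multiplication $\Gamma$ by the complex volume element equals the Hodge star up to a unit factor in each degree, and $\Gamma d=-d^*\Gamma$.

To a section $\psi$ of $\Sp^\pm$ we attach the $\CC^2$-valued form
\[
\rho=\rho(\psi)=\big(\psi\otimes\psi^*,\ \psi\otimes(\psi^c)^*\big).
\]
It satisfies $|\rho|^2=2|\psi|^4$, $\Gamma\rho=\pm\rho$ and $|d\rho|\leq C|\psi||\nabla\psi|$. The second component is complex quadratic in $\psi$, so $\psi\mapsto\rho(\psi)$ is a two-to-one immersion away from $0$. We have
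\[
(d+d^*)(\psi\otimes\varphi^*)=\Di\psi\otimes\varphi^*+\sum_i e_i\cdot\psi\otimes(\nabla_i\varphi)^*.
\]
Apply this endomorphism to $\varphi$ and sum over $\varphi=\psi,\psi^c$. Since $\langle\psi,\nabla_i\psi\rangle+\langle\psi^c,\nabla_i\psi^c\rangle=\p_i|\psi|^2$, we get
\begin{equation}\label{e:contract}
\sum_{\varphi=\psi,\psi^c}\big((d+d^*)(\psi\otimes\varphi^*)\big)(\varphi)=2|\psi|^2\Di\psi+\nabla|\psi|^2\cdot\psi .
\end{equation}
Now pair with $v\cdot\psi$ for a vector $v$. Applying $\Gamma$ shows that $\langle d^*\rho,v\cdot\rho\rangle=\langle d\rho,v\cdot\rho\rangle$. Hence
\begin{equation}\label{e:key}
2\Rea\langle d\rho,v\cdot\rho\rangle=2|\psi|^2\Rea\langle\Di\psi,v\cdot\psi\rangle+\tfrac12\,v(|\psi|^4).
\end{equation}

Let $\cH$ be the tensor product of the harmonic forms on $D$ with $\Lambda^*\RR^2$ (and with $\CC^2$ where needed). A function $a(s)$ with values in $\cH$ is a form on $\Ca$. By \eqref{e:model},
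\begin{equation}\label{e:da}
z^{1/2}da=e\wedge\p_sa+s^{-1}Ba
\end{equation}
for a fixed parallel endomorphism $B$. It preserves $\cH$, because wedging with $\omega_D$ preserves harmonic forms. So these forms are preserved by $d$, by Clifford multiplication with $e$, and by the Hodge star of $g_\Ca$. The orthogonal projection $\Pi$ onto $\cH$ in $L^2(Y_s,g_\Ca)$ therefore commutes with all three. Write $a^\top$ for the part of $a$ not containing $e$, and $Q(a)=\Rea\langle Ba,e\cdot a\rangle$. Then, in the metric $g_\Ca$,
\begin{equation}\label{e:Q}
2\Rea\langle da,\p_s\cdot a\rangle=\p_s|a^\top|^2+2s^{-1}Q(a).
\end{equation}
If $\Gamma a=\pm a$, then $|a^\top|^2=\frac12|a|^2$.

The spinors of the model form the bundle $\Lambda^{0,*}\Ca$. It is the orthogonal sum of the subbundles $\Sp_q=\Lambda^{0,q}D\oplus(\Lambda^{0,q}D)^c$, $0\leq q\leq n-1$, and $\Sp_0$ is spanned by the parallel spinors $1$ and $\overline\Omega_\Ca$. Let $\psi=\sum\psi_q$ be a parallel section of $\Sp^\pm$ over an open subset of $D\times\RR^2$. Then $\sum z^{-q/2}\psi_q$ is harmonic for $g_\Ca$, because closed $(0,q)$-forms and their charge conjugates are harmonic spinors. Formula \eqref{e:Q} is local and applies to its square. Comparing with \eqref{e:key} gives
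\begin{equation}\label{e:Qsign}
Q(\rho(\psi))=\frac1n|\psi|^2\sum_q q|\psi_q|^2\geq0 .
\end{equation}

The next lemma is the main tool. It uses no derivatives of the metrics.

\begin{lemma}\label{l:ODE}
Let $S_j,\ell_j\to\infty$ with $\ell_j/S_j\to\kappa\in[0,1]$, and put $\lambda_j=\ell_jz(S_j)^{1/2}$. Write $s=S_j+\ell_jx$. Let $J$ be a compact interval on which $1+\kappa x>0$, and let $N_j=\{x\in J\}$. Let $g_j$ be smooth metrics on $N_j$ with $\sup|g_j-g_\Ca|\to0$, and let $\psi_j$ be sections of $\Sp^\pm$ for $g_j$ with
\[
|\psi_j|\leq C,\qquad \fint_{N_j}|\nabla\psi_j|^2\leq C\lambda_j^{-2}.
\]
After passing to a subsequence, as functions of $x\in J$,
\[
\|\psi_j\|_s^2\to p\ \text{ and }\ \Pi\rho(\psi_j)\to a\ \text{ uniformly},\qquad \ell_j\fint_Y\Rea\langle\Di\psi_j,\p_s\cdot\psi_j\rangle\rightharpoonup m\ \text{ in }L^2 .
\]
For each $x$, the form $a(x)$ is locally equal to $\rho(\psi)$ for a parallel spinor $\psi$ on $D\times\RR^2$ with $|\psi|^2=p(x)$. Moreover $p\in W^{1,2}(J)$ and
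\begin{equation}\label{e:ODE}
p'=2m-\frac{2\kappa}{n(1+\kappa x)}\fint_D\sum_qq|\psi_q|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The functions $\|\psi_j\|_s^2$ are bounded in $W^{1,2}(J)$, and those defining $m$ are bounded in $L^2(J)$. So $p$ and $m$ exist. By (a), $\fint_{N_j}(|\psi_j|^2-p)^2\to0$. Put $\rho_j=\rho(\psi_j)$ and $a_j=\Pi\rho_j$. We first show that
\begin{equation}\label{e:proj}
\fint_{N_j}|\rho_j-a_j|^2\to0 .
\end{equation}
Fix $A\gg1$ and a neck $N(S,A)\subset N_j$. Divide the metrics by $z(S)$ and rescale forms according to their degree. On this neck, $g_j$ and $g_\Ca$ are then uniformly $o(1)$-close to the complete metric
\[
\bar g_S=g_D+ds^2+\epsilon(S)^2\theta^2\qquad\text{on }Y\times\RR .
\]
For $\bar g_S$, the projection $\Pi$ again commutes with $d$ and $\Gamma$. The Hodge Laplacian on $\ker\Pi$ is bounded below by a positive constant independent of $S$. Indeed, on $S^1$-invariant forms $d+d^*$ differs from the operator of $D\times\RR^2$ by $O(\epsilon)$, and on their orthogonal complement the Bochner formula gives the lower bound $\frac12\epsilon^{-2}-C$.

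So a compactly supported $\beta\in\ker\Pi$ is the sum of an exact form $\beta_1$ and a coexact form $\beta_2$, with $\|\beta_2\|\leq C\|d\beta\|$ in $L^2$. The isometry $\Gamma$ interchanges exact and coexact forms, so $\|\beta_1\|\leq\|\beta_2\|+\|\Gamma\beta\mp\beta\|$. Take $\beta=\zeta(s)(\rho_j-a_j)$, where $\zeta$ is a cutoff on $N(S,A)$ with $|\zeta'|\leq C/A$. Then $\|\Gamma\beta\mp\beta\|$ is $o(1)$ times the norm of $\rho_j$ on the neck. Summing over necks gives $\fint_{N_j}|\rho_j-a_j|^2\leq C\ell_j^{-2}+CA^{-2}+o(1)$, which proves \eqref{e:proj}.

Since $da_j=\Pi d\rho_j$, formula \eqref{e:da} bounds $a_j^\top$ in $W^{1,2}(J)$. Also $\Gamma a_j\mp a_j\to0$ uniformly. So $a_j$ subconverges uniformly to some $a$. By \eqref{e:proj} and continuity, $a(x)$ is at every point of $D$ the square of a spinor of length $p(x)^{1/2}$. If $p(x)>0$, it is locally $\rho(\psi)$ with $\psi$ smooth. As $a(x)$ is closed and coclosed on $D\times\RR^2$, \eqref{e:contract} gives $\Di\psi=0$. Then $|\nabla\psi|^2=\frac12\Delta|\psi|^2=0$.

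Finally, average \eqref{e:key} for $g_j$ over $Y_s$, with $v=\p_s$. On the left, replace $g_j$ by $g_\Ca$ and the second $\rho_j$ by $a_j$. By \eqref{e:proj}, the error $E_j(s)$ satisfies
\[
\int|E_j|\,ds\leq C\lambda_j\Big(\fint_{N_j}|d\rho_j|^2\Big)^{1/2}\cdot o(1)\to0 .
\]
We may now also replace $d\rho_j$ by $\Pi d\rho_j=da_j$, and use \eqref{e:Q}. In the limit $|a^\top|^2=p^2$, so we obtain
\[
(p^2)'+\frac{2\kappa}{1+\kappa x}\fint_DQ(a)=2pm+\tfrac12(p^2)'
\]
in the sense of distributions. With \eqref{e:Qsign} this gives \eqref{e:ODE} on $\{p>0\}$. On $\{p=0\}$ all terms of \eqref{e:ODE} vanish almost everywhere.
\end{proof}

From now on $(X,g)$ is as in Theorem \ref{t:main}.

\begin{proposition}\label{p:compact}
Let $S_j\to\infty$. Let $\chi_j$ be spinors on $X_{S_j}$ with $\Di\chi_j=\mu_j\chi_j$, where $\mu_j\in\RR$ and $\mu_j^2\leq CS_j^{-2}z(S_j)^{-1}$. Suppose that for some fixed $b_0<1$,
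\[
\int_{X_{b_0S_j}}|\chi_j|^2=S_j^2,\qquad\int_{X_{S_j}}|\chi_j|^2\leq CS_j^2 .
\]
Then a subsequence converges in $L^2_{loc}$ to a nonzero parallel spinor.
\end{proposition}

\begin{proof}
Since $R_g\geq0$, the Lichnerowicz formula with a cutoff gives, for each $b<1$,
\begin{equation}\label{e:energy}
\int_{X_{bS_j}}|\nabla\chi_j|^2\leq \frac{C_b}{z(S_j)} .
\end{equation}
Fix a large $s_0$. By \eqref{e:holder} and \eqref{e:energy}, the functions $\|\chi_j\|_s$, $s\geq s_0$, are bounded and equicontinuous in the variable $s/S_j\leq b$. They subconverge to a continuous function $P$ on $[0,1)$, and $\|\chi_j\|_{s_0}\to P(0)$. By \eqref{e:energy} again, $\chi_j$ subconverges on compact sets to a parallel spinor of length $P(0)$. The normalization shows that $P\not\equiv0$.

By (b) and \eqref{e:energy}, Lemma \ref{l:ODE} applies to both components $\chi_j^\pm$, with $\ell_j=S_j$ and any compact $J\subset(-1,0)$. We have $\Di\chi_j^\pm=\mu_j\chi_j^\mp$, and Clifford multiplication is skew. So the two functions $m$ add up to zero, and \eqref{e:ODE} shows that $P^2$ is nonincreasing. Hence $P(0)>0$.
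\end{proof}

\begin{corollary}\label{c:liouville}
Every tempered harmonic spinor on $X$ is parallel.
\end{corollary}

\begin{proof}
If $\chi\neq0$ is tempered, there are $S_j\to\infty$ with $\int_{X_{S_j}}|\chi|^2\leq C\int_{X_{S_j/2}}|\chi|^2$. By Proposition \ref{p:compact}, constant multiples of $\chi$ converge to a nonzero parallel spinor.
\end{proof}

\subsection{Small eigenvalues}
Put $\nu=3\pi/4$. The number $\nu^2$ lies between the first two Dirichlet eigenvalues of the interval $[-1,1]$.

\begin{lemma}\label{l:gap}
For every sufficiently small $\eta>0$ the following holds. Suppose that $\eta^{-1}\leq\ell\leq\eta S$, and that $g'$ is a smooth metric on $N(S,\ell)$ with $|g'-g_\Ca|\leq\eta$ and $R_{g'}\geq-\lambda^{-2}$. Then $(\nu/\lambda)^2$ is not a Dirichlet eigenvalue of $\Di_{g'}^2$ on $N(S,\ell)$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\eta\to0$. Let $\psi_j$ be eigenspinors in $\Sp^+$ or $\Sp^-$ with mean square $1$, and put $\mu_j=\nu/\lambda_j$ and $\varphi_j=\Di\psi_j/\mu_j$. Then $\Di\varphi_j=\mu_j\psi_j$, and $\varphi_j$ also has mean square $1$. By the Lichnerowicz formula and (b), Lemma \ref{l:ODE} applies to $\psi_j$ and $\varphi_j$ on compact subintervals of $(-1,1)$, with $\kappa=0$. Let $p$ and $q$ be the limits of $\|\psi_j\|_s^2$ and $\|\varphi_j\|_s^2$. The functions $\|\psi_j\|_s$ are bounded in $W_0^{1,2}(-1,1)$, so $p$ is continuous on $[-1,1]$, $p(\pm1)=0$, and $p\not\equiv0$.

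Let $w$ be a weak limit of $\fint_Y\Rea\langle\varphi_j,e\cdot\psi_j\rangle$. The $1$-form $v\mapsto\Rea\langle\varphi_j,v\cdot\psi_j\rangle$ has divergence $\mu_j(|\varphi_j|^2-|\psi_j|^2)$. Testing this against functions of $x$, and using \eqref{e:ODE}, we find
\[
p'=2\nu w,\qquad q'=-2\nu w,\qquad w'=\nu(q-p).
\]
So $p+q$ is a constant $c$, and $p''=2\nu^2(c-2p)$. As $w^2\leq pq$, we have $p'(-1)=0$. Therefore $p=\frac c2(1-\cos2\nu(x+1))$ and $0=p(1)=c$, a contradiction.
\end{proof}

Fix such an $\eta$, and take it so small that for large $S$ the scalar Laplacian of $g$ on $N(S,\eta S)$ has at most one Dirichlet eigenvalue below $(\nu/\lambda)^2$. This is possible by min-max, (a), and comparison with an interval.

\begin{lemma}\label{l:small}
For all large $S$, the operator $\Di_g^2$ on $N(S,\eta S)$ has at least two Dirichlet eigenvalues below $(\nu/\lambda)^2$, counted with multiplicity, on each of $\Sp^+$ and $\Sp^-$.
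\end{lemma}

\begin{proof}
Eigenvalues depend continuously on the metric and on $\ell$. By Lemma \ref{l:gap}, the number of them below $(\nu/\lambda)^2$ is constant along any path of admissible pairs $(g',\ell)$. So we may take $\ell=\eta^{-1}$. We now deform the metric by the Ricci-DeTurck flow, as Bamler \cite{Bamler} did in his proof of Gromov's $C^0$ theorem.

Fix $A\gg\ell$. Let $g_0$ be a convex interpolation on $Y\times\RR$ that equals $z(S)^{-1}g$ on $N(S,A)$ and $\bar g=\bar g_S$ outside $N(S,A+1)$. As $S\to\infty$, $\sup|g_0-\bar g|\to0$ and $\sup|\Ric_{\bar g}|\to0$. The curvature of $\bar g$ and its derivatives are bounded independently of $S$. By Simon's theorem \cite{Simon}, the Ricci-DeTurck flow $g(\tau)$ with background $\bar g$ and initial value $g_0$ exists smoothly on $[0,\tau_0]$, remains close to $\bar g$ in $C^0$, and satisfies $|\bar\nabla^kg(\tau)|\leq C_k\tau^{-k/2}$ for $k\geq1$. Here $\tau_0\in(0,1]$ and the $C_k$ are independent of $A$ and of large $S$. The difference $\mathsf h=g(\tau)-\bar g$ satisfies
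\[
(\p_\tau-g^{ab}\bar\nabla_a\bar\nabla_b)|\mathsf h|^2\leq C|\mathsf h|^2+C|\Ric_{\bar g}|^2 .
\]
So $\mathsf h\to0$ uniformly on $[0,\tau_0]$ as $S\to\infty$. By interpolation, $\mathsf h(\tau_0)\to0$ in $C^1$.

The scalar curvature is controlled by the local argument of \cite{BLChen}. It satisfies $\mathcal LR\geq R^2/n$, where $\mathcal L=\p_\tau-\Delta_{g(\tau)}-W$ and $W$ is a vector field with $|W|\leq C\tau^{-1/2}$. For a suitable constant $C_1$, the function $\varrho=\sqrt{1+(s-S)^2}+C_1\sqrt\tau$ has $\mathcal L\varrho\geq0$ and $|\nabla\varrho|^2\leq2$. On $\{\varrho<A\}$ put $b=13n(A-\varrho)^{-2}$. Then $\mathcal Lb\geq-12b^2/(13n)$, so $\mathcal L(R+b)>0$ wherever $R+b=0$. Initially $R+b>0$, and the maximum principle gives $R>-b$ throughout. If $A$ was chosen large enough, then $R\geq-\ell^{-2}$ on $N(S,\ell)$. Thus the metrics $z(S)g(\tau)$ form an admissible path starting at $g$.

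It remains to count at time $\tau_0$. The spinors $1$, $\overline\Omega_\Ca$, $e\cdot1$ and $e\cdot\overline\Omega_\Ca$ of the model are pointwise orthogonal, and two of them lie in each of $\Sp^\pm$. After normalization they satisfy $z^{1/2}|\nabla\psi|\to0$. Since the spin structure is compatible, they define spinors for $g(\tau_0)$, and by $C^1$ convergence these are almost parallel. Multiply them by $\cos(\pi(s-S)/2\ell)$. The resulting two-dimensional spaces have Rayleigh quotients $(1+o(1))(\pi/2\lambda)^2<(\nu/\lambda)^2$.
\end{proof}

Let $\cP$ be the space of parallel spinors on $X$.

\begin{proposition}\label{p:two}
We have $\dim\cP\geq2$. In particular $g$ is Ricci-flat.
\end{proposition}

\begin{proof}
By Lemma \ref{l:small} and domain monotonicity, for large $S$ there is a Dirichlet eigenspinor $\psi$ of $\Di^2$ on $X_{2S}$, in $\Sp^+$, with eigenvalue $\mu^2\leq CS^{-2}z(S)^{-1}$. We have $\int|\nabla\psi|^2\leq\mu^2\int|\psi|^2$, so $\mu\neq0$. By \eqref{e:holder}, at least half of $\int|\psi|^2$ comes from $X_{2b_0S}$, for a fixed $b_0<1$. The spinor $\chi=\psi+\mu^{-1}\Di\psi$ satisfies $\Di\chi=\mu\chi$, $|\chi|\geq|\psi|$ and $\int|\chi|^2=2\int|\psi|^2$. Proposition \ref{p:compact} gives $\cP\neq0$, and hence $\Ric_g=0$.

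Suppose that $\dim\cP=1$. Then $\cP$ spans a line subbundle of $\Sp^+$ or $\Sp^-$, say of $\Sp^+$. The operator $\Di^2=\nabla^*\nabla$ preserves this line bundle and its complement $\cP^\perp\subset\Sp^+$, and acts on the former as the scalar Laplacian. By our choice of $\eta$, one of the two eigenvalues in Lemma \ref{l:small} belongs to $\cP^\perp$. So we may take $\psi$ to be a section of $\cP^\perp$. Then $\chi$ is pointwise orthogonal to $\cP$, and so is its nonzero parallel limit. This is a contradiction.
\end{proof}

\subsection{The K\"ahler structure}

\begin{lemma}\label{l:gauge}
After changing $\Phi$, we have $z^{k/2}|\nabla^k_{g_\Ca}(g-g_\Ca)|\to0$ for all $k\geq0$.
\end{lemma}

\begin{proof}
Let $x_j\to\infty$. On local covers, the Ricci-flat metrics $g_j=z(x_j)^{-1}g$ converge in $C^0$ to the product metric $g_\infty$ of $D\times\RR^2$. So small balls have almost Euclidean volume. By Anderson's theorem \cite{Anderson}, they have harmonic charts of uniform size with uniform $C^k$ bounds. After passing to a subsequence, there are local diffeomorphisms $F_j$ such that $F_j^*g_j$ converges smoothly. The maps $F_j^{-1}$ subconverge uniformly to a distance-preserving map, which is smooth by the Myers-Steenrod theorem. So we may assume that $F_j\to\mathrm{id}$ uniformly and $F_j^*g_j\to g_\infty$ smoothly.

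Now mollify as in \cite{Karcher}. Take a smooth radial probability density on $T_x\Ca$ supported in the ball of radius $cz(x)^{1/2}$, with $c$ small and fixed. Push it forward to a local cover by the exponential map of $g_\Ca$, and let $\Phi'(x)$ be its center of mass for $g$. This does not depend on the local cover. In the charts $F_j$, the integral defining the center of mass converges smoothly, in both variables, to the one for $g_\infty$, whose center of mass is $x$. By the implicit function theorem, $F_j^{-1}\circ\Phi'\to\mathrm{id}$ smoothly. This proves the estimates for $\Phi'$. Near infinity, $\Phi'$ is a proper local diffeomorphism homotopic to $\Phi$ along short geodesics. It has degree one, so it is a diffeomorphism there.
\end{proof}

\begin{proposition}\label{p:kahler}
We have $\dim\cP=2$. If $n=2$, then $g$ is hyperk\"ahler. If $n\geq3$, then $g$ is K\"ahler with a parallel holomorphic volume form $\Omega$, for a complex structure $I$ with $|I-I_\Ca|\to0$.
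\end{proposition}

\begin{proof}
Let $\psi\in\cP$ be a unit section of $\Sp^+$ or $\Sp^-$, and let $S_j\to\infty$. Apply Lemma \ref{l:ODE} with $\ell_j=S_j$. Since $p=1$ and $m=0$, equation \eqref{e:ODE} shows that $a$ is the square of a spinor in $\Sp_0$. By Lemma \ref{l:gauge}, the limits of $\rho(\psi)$ on local covers are parallel forms, so $\rho(\psi)-\Pi\rho(\psi)\to0$ uniformly. Hence the pointwise distance from $\psi$ to $\Sp_0$ tends to zero. It follows that $\dim\cP=2$ and that $\cP$ is asymptotic to $\Sp_0$. If $n=2$, then $\cP$ trivializes $\Sp^+$, so $g$ is hyperk\"ahler.

Let $n\geq3$. For $\psi=c_1+c_2\overline\Omega_\Ca/|\Omega_\Ca|$, the degree two part of $\psi\otimes\psi^*$ is a fixed nonzero multiple of $(|c_1|^2-|c_2|^2)\omega_\Ca$. Choose $\psi\in\cP$ close to $1$ at a distant point. The degree two part of $\psi\otimes\psi^*$ is then a nonzero parallel form, asymptotically proportional to $\omega_\Ca$. Its norm is constant and the end is connected, so a multiple $\omega$ of it is real and satisfies $|\omega-\omega_\Ca|\to0$. The associated parallel endomorphism $I$ has $I^2\to-1$, so $I^2=-1$. Clifford multiplication by $\omega$ acts on $\cP$ with the same eigenvalues $\pm n\sqrt{-1}$ as $\omega_\Ca$ on $\Sp_0$. Thus $\cP$ contains a section of $K_X^{1/2}$, whose square is $\Omega$.
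\end{proof}

This proves part (i). In either case $\Sp=\Lambda^{0,*}X$ and $\cP$ is spanned by $1$ and $\overline\Omega$. In particular, there are no nonzero parallel $(0,q)$-forms for $0<q<n$.

\section{Compactification to a weak Fano manifold}\label{s:comp}

We keep the map $\Phi$ of Lemma \ref{l:gauge}. If $n=2$, then in the first subsection $I$ may be any of the hyperk\"ahler complex structures.

\subsection{Uniqueness}

\begin{lemma}\label{l:ddbar}
In each of the following statements, $f$ can be chosen with $df$ tempered.
\begin{enumerate}[(i)]
\item For every tempered $1$-form $\sigma$ there is a function $f$ with $d^*(df-\sigma)=0$.
\item Every tempered $\bp$-closed $(0,1)$-form equals $\bp f$.
\item Every tempered exact real $(1,1)$-form equals $dd^cf$ with $f$ real.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Solve the equation on $X_S$ with zero boundary values, and put $E(s)=\int_{X_s}|df|^2$. Then $E(S)\leq\int_{X_S}|\sigma|^2$. Test the equation against $\zeta^2(f-c)$, where $\zeta$ cuts off between $Y_s$ and $Y_{s+1}$ and $c$ is the mean of $f$ there. By (a),
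\[
E(s)\leq C\big(E(s+1)-E(s)\big)+C\int_{X_{s+1}}|\sigma|^2 .
\]
So $E(s)\leq\vartheta E(s+1)+Cs^k$ for some $\vartheta<1$ and $k$. Iterating bounds $E(s)$ by a polynomial independent of $S$. Normalize $f$ by a constant and let $S\to\infty$.

(ii) If $\gamma$ is such a form, (i) gives $f$ with $\bp^*(\gamma-\bp f)=0$. Then $\gamma-\bp f$ is a tempered harmonic spinor. It is parallel by Corollary \ref{c:liouville}, and hence zero.

(iii) Integration along $\p_s$ gives a tempered real primitive $\sigma$. By (ii), $\sigma^{0,1}=\bp f$, and then $d\sigma=dd^c\Ima f$.
\end{proof}

\begin{proposition}\label{p:unique}
Let $\omega'\in[\omega]$ be a K\"ahler form with $\omega'^n=\omega^n$ and $\omega'\leq Cz^{1/2}\omega$ at infinity. Then $\omega'=\omega$.
\end{proposition}

\begin{proof}
Write $\omega'-\omega=dd^cf$ with $df$ tempered. The closed form $\Theta=\sum_k\omega^k\wedge\omega'^{\,n-1-k}$ satisfies $dd^cf\wedge\Theta=0$, and $\omega^{n-1}\leq\Theta\leq Cs\,\omega^{n-1}$ at infinity. Put $E(s)=\int_{X_s}df\wedge d^cf\wedge\Theta$. Testing as in the last proof gives $E(s)\leq Cs^{1/2}(E(s+1)-E(s))$. If $E\not\equiv0$, then $E(s)\geq ce^{c\sqrt s}$ for large $s$, which is impossible.
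\end{proof}

\subsection{An almost holomorphic vector field}
For the rest of this section $n\geq3$. Let $\delta>0$ be such that $\delta^2$ is smaller than every positive eigenvalue of the Hodge Laplacian of $D$.

\begin{lemma}\label{l:blowup}
Let $\beta$ be a tempered closed and coclosed form defined near infinity. Let $\beta_0$ be a power of $s$ times an element of $\cH$, possibly zero, and put $M(s)=\sup_{Y_s}|\beta-\beta_0|$. Unless $M=o(|\beta_0|+e^{-\delta s/2})$, there are $s_j\to\infty$ with $M(s_j)\geq c\sup_{Y_{s_j}}|\beta_0|$, $c>0$, such that $(\beta-\beta_0)/M(s_j)$ converges uniformly on $Y_{s_j}$ to a nonzero $\beta_\infty\in\cH$.
\end{lemma}

\begin{proof}
We use the lemma only when $|\beta_0|$ is constant on each $Y_s$; in general, read $|\beta_0|$ as its supremum on $Y_s$. By elliptic estimates on local covers, $M$ grows at most polynomially. Put $w=|\beta_0|+e^{-\delta s/2}$ and suppose that $M(S_j)\geq cw(S_j)$ with $S_j\to\infty$. Let $s_j$ maximize $e^{-\delta|s-S_j|}M(s)$. Then $s_j\to\infty$, $M(s_j)\geq c'w(s_j)$, and $M(s)\leq e^{\delta|s-s_j|}M(s_j)$. So $\beta/M(s_j)$ subconverges smoothly on local covers to a closed and coclosed form on $D\times\RR^2$ that is independent of $y$ and is $O(e^{\delta|s|})$. By separation of variables it lies in $\cH$. The forms $\beta_0/M(s_j)$ also subconverge in $\cH$.
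\end{proof}

\begin{lemma}\label{l:harm}
If $f$ is a real function, harmonic near infinity, with $df$ tempered, then $df=c\,dz+o(|dz|)$ for a constant $c$. There is such a function $u$ with $c=1$.
\end{lemma}

\begin{proof}
The function $z$ is $g_\Ca$-harmonic with nonzero flux through $Y_s$. Choose $c$ so that the $g_\Ca$-flux of $cz$ equals the $g$-flux of $f$. Apply Lemma \ref{l:blowup} to $\beta=df$ and $\beta_0=c\,dz$, and suppose that there is a limit $\beta_\infty$. The $ds$ component of $\beta_\infty$ vanishes by the choice of $c$. On $Y_s$, the form $df$ pairs to zero with the closed forms $\omega_D^{n-1}$ and $\theta\wedge\gamma$, where $\gamma$ is any closed $(2n-3)$-form on $D$. So the other components vanish too, a contradiction.

To get $c\neq0$, apply Lemma \ref{l:ddbar}(i) to $\sigma=*(\zeta\,\theta\wedge\omega_D^{n-1})$, where $\zeta$ is a cutoff equal to $1$ near infinity. This form is coclosed near infinity and has nonzero flux.
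\end{proof}

\begin{lemma}\label{l:b1}
We have $b_1(D)=0$. Consequently $H^{n-1,1}(D)$, $H^{n-2,0}(D)$ and $H^0(D,TD)$ vanish.
\end{lemma}

\begin{proof}
Let $\alpha$ be a closed real $1$-form on $D$, pulled back to the end and multiplied by $\zeta$. Then $\bp\alpha^{0,1}=(d\alpha)^{0,2}$ has compact support. There are no nonzero parallel $(0,2)$-forms. So a compactness argument and the Bochner formula give, for compactly supported $\gamma$,
\[
|\langle\bp\alpha^{0,1},\gamma\rangle_{L^2}|^2\leq C\|\nabla\gamma\|^2=C'(\|\bp\gamma\|^2+\|\bp^*\gamma\|^2).
\]
As $X$ is complete, the usual duality argument gives $\sigma\in L^2$ with $\bp\sigma=\bp\alpha^{0,1}$ and $\bp^*\sigma=0$. By Lemma \ref{l:ddbar}(ii), $\alpha^{0,1}-\sigma=\bp(f_1+\sqrt{-1}f_2)$, with $f_1,f_2$ real and $df_1,df_2$ tempered. Applying $\bp^*$ shows that $\Delta f_2$ is a multiple of the trace of $d\alpha$, which has compact support. So $df_2=O(|dz|)$ by Lemma \ref{l:harm}. Since $\alpha-df_1=2\Rea\sigma\pm d^cf_2$, we get
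\[
\int_{X_s}|\alpha-df_1|^2=O(z).
\]
If $\alpha$ is not exact on $D$, then $\int_{Y_s}(\alpha-df_1)\wedge\theta\wedge\gamma$ is a nonzero constant for some closed $(2n-3)$-form $\gamma$ on $D$. This gives $\|\alpha-df_1\|_s^2\geq c/z$, so the integral above is at least $cz^{n-1}$. This is impossible for $n\geq3$. The last statement follows from Hodge symmetry and Serre duality, as $K_D$ is trivial.
\end{proof}

\begin{proposition}\label{p:hess}
The function $u$ satisfies
\[
dd^cu=dd^c_\Ca z+o(z^{-n}),\qquad|\nabla^k\nabla^2u|=O(z^{-n}),\qquad|\nabla^k\mathcal L_{\nabla u}I|+|\nabla^k\mathcal L_{\nabla u}\Omega|=O(e^{-\delta s/2})
\]
for all $k\geq0$.
\end{proposition}

\begin{proof}
The form $\beta=dd^cu$ is closed, primitive and of type $(1,1)$, hence coclosed. Put
\[
\beta_0=dd_\Ca^cz=\tfrac2nz^{-n}\big(z\omega_D-(n-1)dz\wedge\theta\big).
\]
Suppose that Lemma \ref{l:blowup} gives a limit. As $b_1(D)=0$, it has the form $\beta_\infty=\beta_D+c\,ds\wedge dy$ with $\beta_D$ harmonic on $D$. For a closed $(2n-4)$-form $\gamma$ on $D$, Stokes' theorem and Lemma \ref{l:harm} give
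\[
\int_{Y_s}(\beta-\beta_0)\wedge\theta\wedge\gamma=\int_{Y_s}(d^cu-d^c_\Ca z)\wedge\omega_D\wedge\gamma=o(z^{1-n}).
\]
Divide by $z(s_j)M(s_j)\geq c'z(s_j)^{1-n}$. In the limit $\int_D\beta_D\wedge\gamma=0$, so $\beta_D=0$. Since $\beta_\infty$ is trace-free, $c=0$ as well. This contradiction proves the first estimate.

Next take $\beta=\mathcal L_{\nabla u}\Omega=d(\nabla u\lrcorner\,\Omega)$ and $\beta_0=0$. Since $\Delta u=0$, the form $\beta$ is obtained by contracting $\Omega$ with the anti-hermitian part of $\nabla^2u$, and this part also determines $\mathcal L_{\nabla u}I$. The Hessian is symmetric, so $\beta$ is primitive of type $(n-1,1)$, and hence coclosed. By Lemma \ref{l:b1}, a limit must have the form
\[
\beta_\infty=dw\wedge\beta_1+d\bar w\wedge\beta_2,\qquad w=s+\sqrt{-1}y,
\]
with $\beta_1$ and $\beta_2$ harmonic on $D$ of types $(n-2,1)$ and $(n-1,0)$. As $\beta$ is exact, $\int_{Y_s}\beta\wedge\gamma=0$ for every closed $(n-1)$-form $\gamma$ on $D$. Only the $\theta$ component of $\beta$ contributes. So $\beta_1-\beta_2=0$, and both vanish by type. Hence $\beta=O(e^{-\delta s/2})$. The bounds on derivatives follow from elliptic estimates on local covers.
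\end{proof}

\subsection{The compactification}
Let $Y'$ be a distant level set of $u$. The flow of $\nabla u$ identifies the end of $X$ with the part $\{\tau\geq\tau_1\}$ of $Z=Y'\times\RR$, where $\tau_1>0$ and $\p_\tau=\nabla u$. In the model $\nabla z=2\p_t$, so $\tau=(\frac12+o(1))t$. From now on $\delta$ denotes a positive constant that may decrease. We call a tensor \emph{negligible} if it is $O(e^{-\delta\sqrt\tau})$, with all derivatives, for a translation-invariant metric on $Z$.

We have $\p_\tau g=2\nabla^2u$, and all covariant derivatives of this tensor are $O(1/\tau)$. Integration shows that $g$ and $g^{-1}$ grow at most polynomially in $\tau$. The same follows inductively for the Christoffel symbols and their derivatives, as the $\tau$-derivative of the Christoffel symbols is linear in $\nabla^3u$. So $\p_\tau I$ and $\p_\tau\Omega$ are negligible by Proposition \ref{p:hess}. Hence there are translation-invariant tensors $I_\infty$ and $\Omega_\infty$ on $Z$ such that $I-I_\infty$ and $\Omega-\Omega_\infty$ are negligible. The structure $I_\infty$ is integrable. The form $\Omega_\infty$ vanishes nowhere, because $\nabla u$ preserves volume. The vector fields $\p_\tau$ and $I_\infty\p_\tau$ generate a holomorphic action $\phi_c$, $c\in\CC$, on $(Z,I_\infty)$.

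\begin{proposition}\label{p:bundle}
$(Z,I_\infty)$ is the complement of the zero section in an ample line bundle $L'$ over a compact complex manifold $D'$, with $\tau\to\infty$ at the zero section. Moreover $\deg L'=\deg L$, and for a hermitian metric $h'$ of positive curvature on $L'$, the Calabi ansatz $g'$ built from $h'$ satisfies
\begin{equation}\label{e:equiv}
\tau^{-o(1)}g'\leq g\leq\tau^{o(1)}g'.
\end{equation}
\end{proposition}

\begin{proof}
We first show that $\phi_{2\pi\sqrt{-1}}=\mathrm{id}$. Let $s_j\to\infty$ and $\epsilon_j=\epsilon(s_j)$. On local covers, $I_\infty$ converges smoothly to the complex structure of $D\times\CC$, and $\epsilon_j^{-1}\p_\tau\to\p_s$, $\epsilon_j^{-1}I_\infty\p_\tau\to\p_y$. Lift $\phi_c$ by following the flow, and compose with the deck transformation $y\mapsto y-2\pi\epsilon_j$. For bounded $c$, the resulting local holomorphic maps $\tilde\phi_c$ move points by $\epsilon_j(c-2\pi\sqrt{-1})$ in the $\CC$ direction, up to an error $o(\epsilon_j)$. By Brouwer's theorem there are $c_j\to2\pi\sqrt{-1}$ such that $\tilde\phi_{c_j}$ fixes the $\CC$ coordinate of a chosen point over $Y_{s_j}$.

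Let $d_j$ be the largest displacement of $\tilde\phi_{c_j}$ over $Y_{s_j}$. These maps commute with the flow of $\epsilon_j^{-1}\p_\tau$, so the displacement is $O(d_j)$ on each neck $N(s_j,A)$. Suppose that $d_j\neq0$ along a subsequence. In smoothly converging holomorphic charts, $(\tilde\phi_{c_j}-\mathrm{id})/d_j$ then subconverges to a nonzero holomorphic vector field on $D\times\CC$. It is independent of $y$, hence invariant under $\CC$. By Lemma \ref{l:b1} it is a constant multiple of $\p_w$, and by the choice of $c_j$ it is zero. So $d_j=0$ for large $j$. Thus $\phi_{c_j}$ fixes a real hypersurface and is the identity. Let $j\to\infty$.

The description of the flow on local covers also shows that no distant orbit of $I_\infty\p_\tau$ closes before time $2\pi$, and by translation no orbit does. So $\CC/2\pi\sqrt{-1}\mathbb Z\cong\CC^*$ acts freely, properly and cocompactly on $Z$. This defines $L'\to D'$.

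Let $\bar u$ be the average of $u$ over the circle action. Then $\bar u-u$ is negligible, since $du(I\nabla u)=0$. A distant level set of $\bar u$ is the unit circle bundle of a hermitian metric on $L'$, with connection form $\theta'=d^c\bar u/\p_\tau\bar u$. By Lemma \ref{l:harm} and Proposition \ref{p:hess}, $d\theta'$ is asymptotic to $\omega_D$ on the complex tangent spaces of the level set, and $\theta'\wedge(d\theta')^{n-1}=(1+o(1))\theta\wedge\omega_D^{n-1}$. So $L'$ is ample, and the integers $\deg L'$ and $\deg L$ agree.

For \eqref{e:equiv}, let $\mathcal V$ be the plane tangent to the $\CC^*$-orbits, and let $g=g^H+g^{\mathcal V}$ be the associated orthogonal splitting. Proposition \ref{p:hess} gives
\[
\p_\tau g=\frac1{n\tau}\big(g^H-(n-1)g^{\mathcal V}\big)+o(\tau^{-1}),\qquad|\p_\tau|^2\asymp\tau^{\frac1n-1}.
\]
Write a translation-invariant vector field as $W=W^H+b\,\p_\tau$, with $W^H\perp\mathcal V$ and $b\in\CC$ acting through $I_\infty$. Differentiating $|W^H|^2$ and the orthogonality relation gives
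\[
\p_\tau|W^H|^2=\big(\tfrac1n+o(1)\big)\tau^{-1}|W^H|^2,\qquad|\p_\tau b|\,|\p_\tau|=o(\tau^{-1})|W^H| .
\]
Let $a_1$ and $b_1$ be the values of $|W^H|$ and $b$ at $\tau_1$. Then $|W^H|=\tau^{\frac1{2n}+o(1)}a_1$ and $|b-b_1||\p_\tau|\leq\tau^{o(1)}|W^H|$. So, up to factors $\tau^{o(1)}$, $|W|^2$ equals $\tau^{1/n}a_1^2+\tau^{1/n-1}|b_1|^2$. This is comparable to $|W|_{g'}^2$.
\end{proof}

We now attach $D'$. The weight in the next proof is a local version of the one introduced in \cite[Section 2]{HSVZ}.

\begin{proposition}\label{p:charts}
The space $\oX=X\cup D'$ is a compact complex manifold in which $D'$ is a smooth divisor with normal bundle $L'$. The form $\Omega$ has a simple pole along $D'$, and the form $\omega_m$ of \eqref{e:ansatz} is uniformly equivalent to $g'$ near $D'$.
\end{proposition}

\begin{proof}
Give $\oX$ the topology of $L'$ near $D'$. Let $(w',w_n)$, $|w'|<2$, be local coordinates on $L'$ with $w_n$ linear on the fibers. Put $T=-\log|w_n|^2=2\tau+O(1)$, and use the cylindrical metric $|dw'|^2+|dw_n/w_n|^2$. In this metric $|\Omega|$ is bounded above and below. Since $I-I_\infty$ is negligible, for $T_0$ large the functions
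\[
\varrho=|w'|^2+T_0/T,\qquad|w'|^2+T^2,\qquad\varphi=|w'|^2-\delta\sqrt T
\]
are strictly $I$-plurisubharmonic on $\{T\geq T_0,\ |w'|\leq1\}$. The Levi form of $\varphi$ is at least $cT^{-3/2}$. The domain $U=\{T>T_0,\ \varrho<1\}$ is Stein, as $-\log(1-\varrho)+|w'|^2+T^2$ exhausts it.

Let $\gamma_k=\bp_Iw_k$ for $k<n$, and $\gamma_n=\bp_I\log w_n$. These forms are $\bp_I$-closed and $O(e^{-\delta\sqrt T})$. Apply H\"ormander's theorem \cite[VIII.6.1]{Demailly} to $\gamma_k\wedge\Omega$, with weight $\varphi$ and K\"ahler metric $dd^c\varphi$. It gives $v_k$ with $\bp_Iv_k=\gamma_k$ and
\[
\int_U|v_k|^2e^{\delta\sqrt T}\leq C\int_UT^{3/2}|\gamma_k|^2e^{\delta\sqrt T}<\infty .
\]
By interior estimates, $v_k$ is negligible on $\{|w'|\leq\frac12\}$. The functions $\hat w'=w'-v'$ and $\hat w_n=w_ne^{-v_n}$ are $I$-holomorphic.

In the coordinates $(w',\log w_n)$, the map $\hat w$ is $C^1$-close to the identity for large $T$, so it is injective there. It extends continuously by $(w',0)$ on $D'$, and is a chart by invariance of domain. The transition maps between such charts are continuous, and holomorphic off $D'$, hence holomorphic. Along $D'$, they and the ratios of the functions $\hat w_n$ agree with those of $L'$. This identifies the normal bundle.

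Finally, $|\Omega|$ is comparable to $|d\hat w'\wedge d\hat w_n/\hat w_n|$, so the pole is simple. The metrics $\omega_m$ and $g'$ are comparable to $T^{1/n}|dw'|^2+T^{1/n-1}|dw_n/w_n|^2$, written in the coordinates $\hat w$ and $w$ respectively. These two expressions differ by a negligible tensor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} for $n\geq3$]
We have $-K_{\oX}=[D']$. Since $L'$ is ample, $[D']$ has a hermitian metric of positive curvature near $D'$. Compose $-\log|S_{D'}|^2$ with a convex increasing function that is constant for bounded values and is the identity for large values. This gives a smooth metric on $[D']$ whose curvature form $\omega_0$ is semipositive everywhere and positive near $D'$. By the Siu-Demailly criterion \cite{DemaillyMorse}, $[D']$ is big and $\oX$ is Moishezon. The Kawamata-Viehweg theorem, applied on a projective modification, gives $H^2(\oX,\mathcal O)=H^2(\oX,K_{\oX}+D')=0$. So every class in $H^2(\oX,\RR)$ contains a closed real $(1,1)$-form.

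The end of $X$ retracts onto circle bundles over both $D$ and $D'$, so $b_1(D')=b_1(D)=0$. By the Gysin sequence, $H^2(\oX,\RR)\to H^2(X,\RR)$ is onto. Hence there is a smooth closed real $(1,1)$-form $\beta$ on $\oX$ whose restriction to $X$ lies in $[\omega]$. It is tempered, so $\omega=\beta+dd^cf$ by Lemma \ref{l:ddbar}(iii). We now glue as in \cite{CH,HSVZ}. Let $\zeta$ have compact support in $X$ and equal $1$ near the set where $\omega_0$ fails to be positive. For large $A$, the form $\beta+dd^c(\zeta f)+A\omega_0$ is K\"ahler on $\oX$. Thus $\oX$ is projective with $-K_{\oX}$ nef and big, which proves (ii).

Let $\omega'$ be the generalized Tian-Yau metric with the class and the volume form of $\omega$. By Proposition \ref{p:charts} and \eqref{e:equiv}, $\omega'\leq z^{o(1)}\omega$ at infinity. Proposition \ref{p:unique} gives $\omega'=\omega$, as well as the uniqueness statement in (iii).
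\end{proof}

\section{$\mathrm{ALH}^*$ gravitational instantons and the spin hypothesis}\label{s:ALH}

\begin{proof}[Proof of Theorem \ref{t:surface}, and of Theorem \ref{t:main} for $n=2$]
By Proposition \ref{p:kahler}, $g$ is hyperk\"ahler. By Lemma \ref{l:gauge}, $Y_s$ has area $O(z^{1/2})$ and second fundamental form $O(z^{-1/2})$, and $|\Rm|=O(z^{-1})$. So the boundary term in the Chern-Gauss-Bonnet formula for $X_s$ tends to zero, and $\int_X|\Rm|^2<\infty$. The volume growth has order $4/3$, so $g$ is not flat. By \cite[Theorem 1.2]{SZ}, a non-flat complete hyperk\"ahler $4$-manifold with square-integrable curvature is of type ALE, ALF, ALG, $\mathrm{ALG}^*$, ALH or $\mathrm{ALH}^*$. Only the last has this volume growth, and in that case the convergence to the model is exponential \cite[Section 6.5]{SZ}. This proves Theorem \ref{t:surface}.

By \cite[Theorem 1.4(i)]{HSVZ}, an $\mathrm{ALH}^*$ gravitational instanton is, in one of its complex structures, a generalized Tian-Yau metric on the complement of a smooth anticanonical curve in a weak del Pezzo surface. The uniqueness statement is Proposition \ref{p:unique}.
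\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Suppose that $R_g\geq0$. If $n\geq3$, then $b_1(D)=0$ by Lemma \ref{l:b1}, and $\deg L=(-K_{\oX})^n$ by Proposition \ref{p:bundle}. If $n=2$, both $\deg L$ and $(-K_{\oX})^2$ equal the order of the torsion subgroup of $H_1$ of the end. As in \cite[Corollary 1.3]{HSVZ}, the bound now follows from the boundedness of weak Fano manifolds \cite{Birkar}.
\end{proof}

Finally we show that the spin hypothesis is needed. The construction imitates Witten's Kaluza-Klein bubble \cite{Witten2}.

\begin{proposition}\label{p:example}
For every Calabi model space there is a complete metric on a $2$-plane bundle over $D$ which equals $g_\Ca$ outside a compact set and has $R\geq0$ and $R\not\equiv0$.
\end{proposition}

\begin{proof}
Write $g_\Ca=dr^2+a^2\theta^2+b^2g_D$, with $r=0$ on a distant level set, so that $a_0=a(0)$ is small. With $k=2n-2$, any metric of this form has
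\[
R=-2\frac{a''}a-2k\frac{b''}b-2k\frac{a'b'}{ab}-k(k-1)\frac{b'^2}{b^2}-\frac k4\frac{a^2}{b^4}.
\]
In the model $2a'/a+kb'/b=0$. So replacing $a$ by $fa$ gives $R=-2f''/f+\frac k4a^2b^{-4}(1-f^2)$. Take $f=F(r/a_0)$ on $\{r\geq0\}$, where $F$ is smooth and concave, $F=\sin$ on $[0,1]$, and $F=1$ on $[3,\infty)$. Then $R\geq0$. On $[0,a_0]$, also replace the argument $r$ of $a$ and $b$ by $a_0G(r/a_0)$, where $G$ is a fixed smooth function that vanishes near $0$ and is the identity near $1$. On this interval $R=2a_0^{-2}+O(a_0^{-1})>0$, and the circle now closes smoothly at $r=0$.
\end{proof}

\end{document}
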